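# Corrected cross-validation intervals for the prediction risk of penalized estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cross-validation estimates of prediction risk are usually reported with a standard error that treats the held-out errors as independent. In high dimensions the resulting intervals are too short, and a provably correct replacement has been missing for the lasso. We prove a central limit theorem for generalized cross-validation (GCV) around the risk of the fitted model. The limiting variance is the naive one plus an additive correction, $4\,\mathrm{df}/(n-\mathrm{df})$, where $\mathrm{df}$ denotes the degrees of freedom. This gives asymptotically exact confidence intervals from a single fit. The result covers the lasso and other polyhedral penalties and, after a small randomization, every convex penalty with a unique solution. It assumes Gaussian features, but allows an arbitrary unknown covariance, any dimension, and nonlinear, heteroskedastic responses. It requires no sparsity, smoothness or strong convexity. The proof rests on two exact identities that compare estimators trained on overlapping samples.

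## 1 Introduction

An estimate of prediction risk is of limited use without a measure of its accuracy. The usual error bar for cross-validation is the standard deviation of the held-out errors divided by $\sqrt n$. This would be right if the errors were independent, but each observation also trains the fits on which the others are tested. Bates et al. (2024) show by simulation that the resulting intervals can miss badly in high dimensions. Their nested cross-validation improves coverage in experiments, but has no coverage theorem.

The problem is hardest for nonsmooth estimators. For the lasso with a number of active variables proportional to $n$, GCV is known to be consistent (Miolane and Montanari, 2021; Celentano et al., 2023). For strongly convex penalties, its error is $O_p(n^{-1/2})$ (Bellec, 2023). A rate does not give an interval, however. The degrees of freedom of the lasso are discontinuous in the data, which obstructs the expansions available for smooth estimators. Our first question is therefore:

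> Does GCV for the lasso satisfy a central limit theorem around the risk of the fitted model?

A limit law is useful only if its variance can be estimated. That variance could depend on the feature covariance and the signal, neither of which can be estimated well in this regime. This raises a second question:

> Can an interval with the correct coverage be computed from a single fit?

We answer both questions affirmatively. For the lasso, with $R$ the risk and $\hat\kappa$ the sample kurtosis of the residuals,
$$
\frac{\sqrt n\,\log(\mathrm{GCV}/R)}{\sqrt{\hat\kappa-1+4\,\mathrm{df}/(n-\mathrm{df})}}\ \xrightarrow{d}\ \mathcal N(0,1).
$$

Our starting point is an idea that Bellec, Du, Koriyama, Patil and Tan (2023) developed for point estimation in ensembles. For two estimators trained on overlapping samples, the inner product of their residuals on the overlap, adjusted by degrees of freedom, reproduces the inner product of their out-of-sample errors. We apply this comparison to the full sample and a subsample that omits about $\sqrt n$ observations, and we make it exact.

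### 1.1 Summary of results

1. **Exact identities for overlapping samples.** For any two convex penalties, the angle between residuals on the overlap has the same mean as the angle between leave-one-out errors (Theorem 1). The likelihood ratio between the fits at two sample sizes is explicit (Theorem 2).

2. **Corrected intervals.** We add one term to the naive variance (Definition 1) and prove that the resulting interval is asymptotically exact (Theorem 4). The conditions on the fit concern only its training error and degrees of freedom. For the lasso, they hold without any sparsity assumption (Proposition 3).

3. **Undercoverage of the naive interval.** Approximate leave-one-out cross-validation has the same limit law as GCV, and we compute the limiting coverage of its usual interval (Theorem 6). In a Gaussian linear model with $\mathrm{df}=n/2$, a nominal 90% interval for the lasso covers with probability about 66%.

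### 1.2 Related work

**Inference for cross-validation.** Bengio and Grandvalet (2004) show that the variance of $K$-fold cross-validation has no universally unbiased estimator. Austern and Zhou (2020) and Bayle et al. (2020) prove central limit theorems under stability conditions. To our knowledge, these conditions have not been verified for the lasso with $\mathrm{df}\asymp n$. The closest recent result is that of Park and Lee (2026), who give single-fit intervals for the realized log loss of a logistic model with many predictors, using one-step leave-one-out approximations. We treat squared loss with arbitrary nonsmooth penalties. For ordinary least squares, the relevant distributions are known exactly (Breiman and Freedman, 1983; Leeb, 2008). For fixed designs, Bellec and Zhang (2021) quantify the error of Stein's unbiased estimate of the in-sample risk.

**GCV and approximate leave-one-out.** GCV goes back to Craven and Wahba (1979), and approximate leave-one-out (ALO) was analyzed by Rad and Maleki (2020). Recent work treats ALO for nonsmooth penalties (Bellec, 2025; Lin et al., 2026). In particular, Bellec (2026) obtains the rate $n^{-1/2}$ for general strongly convex penalties. These results bound the error and do not identify its distribution.

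**Origins of the arguments.** Treating the noise as an extra design column, and comparing fits through their overlap, both come from Bellec et al. (2023). Their identity is approximate and assumes strong convexity. Bellec (2025) uses rotational invariance to relate ALO to GCV. Determinant-weighted laws for convex estimators appear in Taylor et al. (2016), Asgari et al. (2025) and Bellec (2025, 2026). The link between in-sample and leave-one-out signs is used for quantile regression by Gibbs et al. (2025).

### 1.3 Organization

Section 2 sets notation and Section 3 defines the corrected interval. Section 4 gives the exact identities, and Section 5 gives the limit theorems. Section 6 discusses what remains open. Proofs are in the supplement.

## 2 Background

### 2.1 Penalized estimator and prediction risk

We observe i.i.d. pairs $(x_i,y_i)\in\mathbb R^p\times\mathbb R$ for $i\in[n]$, collected in $(X,y)$. For a deterministic, closed, proper convex penalty $g$, let
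$$
\hat\beta\in\operatorname*{argmin}_{b\in\mathbb R^p}\ \tfrac12\|y-Xb\|^2+g(b),\qquad r=y-X\hat\beta. \tag{1}
$$
The target is the risk of the fitted model at an independent test point,
$$
R=\mathbb E\big[(y_0-x_0^\top\hat\beta)^2\mid X,y\big].
$$

We say that (1) is *well posed at size $k$* if, for Lebesgue-almost every $X\in\mathbb R^{k\times p}$, it has exactly one minimizer for every $y$. The penalty is not rescaled when the sample size changes. Strongly convex penalties are well posed at every size. So are the lasso (Tibshirani, 2013) and all polyhedral norms (Schneider and Tardivel, 2022).

The map $y\mapsto r$ is the 1-Lipschitz gradient of a convex function, namely the optimal value of (1). Its Jacobian $V=\partial r/\partial y$ therefore exists almost everywhere, is symmetric, and satisfies $0\preceq V\preceq I$. We write
$$
N=\operatorname{tr}V,\qquad N_2=\operatorname{tr}V^2,\qquad \mathrm{df}=n-N.
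$$
If $g$ is polyhedral, then $V$ is an orthogonal projection and $N_2=N$. For the lasso, $\mathrm{df}$ is the number of nonzero coefficients (Tibshirani and Taylor, 2012).

### 2.2 GCV and the naive interval

Define
$$
\mathrm{GCV}=\frac{\|r\|^2/n}{(1-\mathrm{df}/n)^2},\qquad 
\mathrm{ALO}=\frac1n\sum_{i=1}^n\frac{r_i^2}{V_{ii}^2},\qquad 
\hat\kappa=\frac{n\sum_i r_i^4}{\|r\|^4}.
$$
Fix $\alpha\in(0,1)$, and let $z_\alpha$ be the standard normal quantile of order $1-\alpha/2$. The *naive interval* treats the summands of ALO as independent:
$$
\mathrm{ALO}\pm\frac{z_\alpha}{n}\Big[\sum_{i=1}^n\big(r_i^2/V_{ii}^2-\mathrm{ALO}\big)^2\Big]^{1/2}. \tag{2}
$$
In effect, it assigns the variance $(\hat\kappa-1)/n$ to the relative error.

## 3 Proposed variance correction

**Definition 1 (Corrected interval).** Let $\zeta\sim\mathcal N(0,1)$ be independent of the data, and set
$$
\hat R=\mathrm{GCV}\cdot\exp\Big(\frac{2\zeta\sqrt{N-N_2}}{N}\Big),\qquad 
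\hat s^2=\underbrace{\hat\kappa-1}_{\text{naive}}+\underbrace{\frac{4\,\mathrm{df}}{n-\mathrm{df}}}_{\text{correction}}.
$$
The corrected interval is
$$
\big[\hat R\,e^{-z_\alpha\hat s/\sqrt n},\ \hat R\,e^{z_\alpha\hat s/\sqrt n}\big]. \tag{3}
$$

**Remark 1 (Special cases).**

(a) For a polyhedral penalty, $\hat R=\mathrm{GCV}$ and there is no randomization. For the lasso, (3) needs only the residuals and the number of active variables.

(b) When $\mathrm{df}=o(n)$, the correction vanishes.

(c) In a Gaussian linear model, $\hat\kappa\to3$ and $\hat s^2\approx2(n+\mathrm{df})/(n-\mathrm{df})$.

**Remark 2 (Role of the randomization).** For a general penalty, the variance of GCV involves $N_2$, which we do not assume to concentrate. The factor containing $\zeta$ adds exactly the variance needed to remove $N_2$ from the limit. Corollary 5 gives versions without randomization.

## 4 Non-asymptotic identities for Gaussian responses

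In this section, $x_i\sim\mathcal N(0,\Sigma)$ with $\Sigma\succ0$, and $y_i=x_i^\top\beta_0+\varepsilon_i$ with independent noise $\varepsilon_i\sim\mathcal N(0,\sigma^2)$, $\sigma>0$. We denote this law by $\mathbb Q$.

Choose a square matrix $\bar\Theta$ with $\bar\Theta^\top\Sigma\bar\Theta=I_p$, and define
$$
Z=[\,\varepsilon/\sigma,\ X\bar\Theta\,],\qquad h(b)=\big(\sigma,\ \bar\Theta^{-1}(\beta_0-b)\big),\qquad h=h(\hat\beta). \tag{4}
$$
Then $Z$ has i.i.d. standard normal entries, and
$$
r=Zh,\qquad R=\|h\|^2.
$$
We call $h$ the *fit*. It depends on the data only through $Z^\top Z$. Replacing $Z$ by $\Omega Z$, with $\Omega$ orthogonal, sends $r$ to $\Omega r$ and $V$ to $\Omega V\Omega^\top$. We write $Z_K$ for the rows indexed by $K$, and $\angle(\cdot,\cdot)\in[0,\pi]$ for the angle between two vectors.

### 4.1 Residuals on the overlap

When the cross term of Bellec et al. (2023) is normalized by the two diagonal terms, the degrees of freedom cancel and a statement about angles remains. In mean, that statement is exact.

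**Theorem 1 (Overlap identity).** *For $j=1,2$, let $h_j$ be the fit on a set of rows $I_j$, with a convex penalty that is well posed at sizes $|I_j|$ and $|I_j|-1$. Let $i\in K\subset I_1\cap I_2$, and let $h_j^{-i}$ be the fit with row $i$ removed. Let $\mathcal F$ be generated by the rows outside $K$. Then, under $\mathbb Q$,*
$$
\mathbb E\big[\angle(Z_Kh_1,Z_Kh_2)\mid\mathcal F\big]=\mathbb E\big[\angle(h_1^{-i},h_2^{-i})\mid\mathcal F\big].
$$
*The same holds if $h_2=h_2^{-i}$ is a fixed nonzero vector.*

### 4.2 Changing the sample size

Let $V_\perp$ be the compression of $V$ to the hyperplane $r^\perp$, and let $e_m(V_\perp)$ be the $m$th elementary symmetric polynomial of its eigenvalues. Define
$$
L_m=\Big(\frac{2R}{\|r\|^2}\Big)^{m/2}\,\frac{\Gamma(n/2)}{\Gamma((n-m)/2)}\,\frac{e_m(V_\perp)}{\binom{n-1}{m}},
$$
with $L_m=0$ if $r=0$. Let $h^\circ$ and $r^\circ$ be the fit and the residual vector from the first $n-m$ rows. Let $Z^*$ be obtained from $Z$ by projecting each of its last $m$ rows onto $(h^\circ)^\perp$.

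**Theorem 2 (Likelihood ratio between sample sizes).** *Let $1\le m\le n-2$, and let (1) be well posed at sizes $n$ and $n-m$. Under $\mathbb Q$, for every measurable $\phi\ge0$,*
$$
\mathbb E\big[L_m\,\phi(h,\|r\|,Z^\top Z)\big]=\mathbb E\big[\phi(h^\circ,\|r^\circ\|,Z^{*\top}Z^*)\,\mathbb 1\{r^\circ\ne0\}\big].
$$
*In particular, $\mathbb E L_m\le1$.*

**Remark 3 (Finite-sample confidence bound).** The only unobserved quantity in $L_m$ is $R$, so Markov's inequality gives an upper confidence bound. For the lasso, $e_m(V_\perp)\ge\binom{N-1}{m}$. Hence, for any fixed $m$ and all $n,p,\Sigma,\beta_0,\sigma$ and penalty levels, with probability at least $1-\alpha$,
$$
R\le\frac{\|r\|^2}{2}\left[\frac{\Gamma((n-m)/2)\binom{n-1}{m}}{\alpha\,\Gamma(n/2)\binom{N-1}{m}}\right]^{2/m}.
$$
The right side is read as $+\infty$ when $N\le m$.

## 5 Asymptotic analysis for general responses

We now let $n\to\infty$. The dimension $p$, the covariance $\Sigma$, the penalty $g$ and the matrix $\Theta$ below may all depend on $n$. We write $\mathbb P$ for the law of the data.

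**Assumption 1 (Features and response).** We have $x\sim\mathcal N(0,\Sigma)$ with $\Sigma\succ0$, and $y=F(\Theta^\top x,\xi)$. Here $\Theta\in\mathbb R^{p\times d}$ satisfies $\Theta^\top\Sigma\Theta=I_d$, and $\xi$ is independent of $x$. The integer $d$, the function $F$ and the law of $\xi$ do not depend on $n$. The pair $(\Theta^\top x,y)$ has a Lebesgue density, and $\mathbb Ey^4<\infty$.

This includes linear models with non-Gaussian noise, as well as nonlinear and heteroskedastic multi-index models. The statistician does not need to know $\Sigma$, $\Theta$, $d$ or $F$.

**Assumption 2 (Penalty).** Problem (1) is well posed at every size $k$ with $|k-n|\le n^{2/3}$.

**Assumption 3 (No interpolation).** We have $\|r\|^2/n=O_p(1)$ and $n/(n-\mathrm{df})=O_p(1)$.

Both quantities in Assumption 3 are observed.

**Proposition 3 (Examples).** *Under Assumptions 1 and 2, Assumption 3 holds in each of the following cases, where $c,C>0$ are constants.*

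1. *The penalty is minimized at zero, and $p\le(1-c)n$.*
2. *The penalty is minimized at zero, $g(b)-cn\,b^\top\Sigma b$ is convex, and $p\le Cn$.*
3. *The penalty is $\lambda\|b\|_1$ with $\lambda\ge c\sqrt n$, the eigenvalues of $\Sigma$ lie in $[c,C]$, and $p\le Cn$.*

### 5.1 Guarantees for the corrected interval

**Theorem 4 (Central limit theorem).** *Under Assumptions 1–3,*
$$
\frac{\sqrt n\,\log(\hat R/R)}{\hat s}\ \xrightarrow{d}\ \mathcal N(0,1).
$$
*Consequently, the interval (3) covers $R$ with probability tending to $1-\alpha$.*

The theorem itself places no condition on $p$ or on the spectrum of $\Sigma$.

**Corollary 5 (Without randomization).** *Suppose Assumptions 1–3 hold.*

1. *If $g$ is polyhedral, Theorem 4 holds with $\hat R=\mathrm{GCV}$.*
2. *If $N_2/n-c_n\to0$ in probability for some deterministic $c_n$, then*
$$
\frac{\sqrt n\,\log(\mathrm{GCV}/R)}{\sqrt{\hat\kappa-1+4(nN_2/N^2-1)}}\ \xrightarrow{d}\ \mathcal N(0,1).
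$$
3. *For every penalty, the interval (3) with $\mathrm{GCV}$ in place of $\hat R$ has asymptotic coverage at least $1-2\alpha$.*

### 5.2 Undercoverage of the naive interval

**Theorem 6 (ALO and the naive interval).** *Under Assumptions 1–3,*
$$
\mathrm{ALO}/\mathrm{GCV}=1+o_p(n^{-1/2}).
$$
*Hence ALO may replace GCV in Theorem 4 and in the limit laws of Corollary 5. Suppose in addition that $g$ is polyhedral, and that $\mathrm{df}/n\to\delta$ and $\hat\kappa\to\kappa$ in probability. Then the coverage of (2) converges to*
$$
2\Phi\bigg(z_\alpha\Big[1+\frac{4\delta}{(\kappa-1)(1-\delta)}\Big]^{-1/2}\bigg)-1,
$$
*where $\Phi$ is the standard normal distribution function.*

The naive interval is therefore asymptotically valid in this setting if and only if $\delta=0$.

### 5.3 Proof outlines

**The likelihood ratio.** An observation with zero residual can be deleted without changing the fit. We compute the density of the event that $m$ given residuals vanish in two ways. In sample, rotational invariance expresses it through $\|r\|$ and $V$. Out of sample, it is a Gaussian density with variance $R$. Equating the two gives Theorem 2.

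**The limit law.** For $m\approx t\sqrt n$, the variable $L_m$ is approximately
$$
\exp\Big(-\frac t2\sqrt n\log\frac{\mathrm{GCV}}{R}-\frac{t^2}{8}\Big(\frac{4nN_2}{N^2}-2\Big)\Big).
$$
Theorem 2 thus supplies a Laplace transform, without differentiating $\mathrm{df}$. To pass to the limit, we need to know that deleting $m$ rows barely moves the fit. Convexity gives this for the residuals on the overlap, and Theorem 1 carries it over to the fit.

**General responses.** The non-Gaussian part of the data affects the fit only through a Gram matrix of fixed size. A change of measure on that matrix produces the kurtosis term.

## 6 Discussion

The usual cross-validation variance omits a term that, for the lasso, depends only on the fraction of degrees of freedom used. Adding it gives asymptotically exact intervals at the cost of one fit. The results are asymptotic, apart from Section 4, and we have not studied finite-sample coverage numerically. Three questions remain open.

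**Comparing two estimators.** A union bound gives simultaneous intervals over a fixed finite grid of penalties. An exact interval for a difference of risks would need a joint limit law, which we do not prove.

**Other forms of cross-validation.** Our results concern GCV and ALO. They do not cover $K$-fold or exact leave-one-out cross-validation.

**Other losses and designs.** Rotational invariance is essential to the proof. Logistic loss, discrete responses and non-Gaussian features would need further ideas.

---

# Supplement

Appendix A proves the results of Section 4, and Appendix B proves those of Section 5.

## A Proofs in Section 4

### A.1 Preparatory inequalities

**Lemma 7.** *Fix a convex penalty.*

(a) *For data matrices $Z,Z'$ of the same size, with fits $h,h'$ and residuals $r,r'$,*
$$
\|r-r'\|^2\le\|Z-Z'\|_F\,\big(\|r\|\|h'\|+\|r'\|\|h\|\big).
$$

(b) *Let $h,h'$ be the fits on sets of rows $I\supset I'$, and let $J=I\setminus I'$. Then*
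$$
\|Z_{I'}(h-h')\|^2+\|Z_Jh\|^2\le(Z_Jh)^\top(Z_Jh'). \tag{5}
$$
*In particular, the two residual vectors, padded with zeros, are at distance at most $\|Z_Jh'\|$.*

*Proof.* Define $\tilde g(h(b))=g(b)$, and set $\tilde g=+\infty$ off the range of $h(\cdot)$. The optimality condition is $-Z^\top Zh\in\partial\tilde g(h)$. Monotonicity of $\partial\tilde g$ gives
$$
(Z^\top r-Z'^\top r')^\top(h-h')\le0.
$$
With $E=Z-Z'$, this rearranges to $\|r-r'\|^2\le r^\top Eh'-r'^\top Eh$, which proves (a). The same inequality for $Z_I$ and $Z_{I'}$ is (5). The left side of (5) is the squared distance between the padded residuals. That distance is at least $\|Z_Jh\|$, so the last claim follows from Cauchy–Schwarz. ∎

### A.2 Proof of Theorem 1

Let $z_i$ be row $i$ of $Z$. If $z_i^\top h_j=0$, then $h_j$ satisfies the optimality condition without row $i$. By uniqueness, $h_j=h_j^{-i}$, and so $z_i^\top h_j^{-i}=0$. This has probability zero, because $h_j^{-i}$ is nonzero and independent of $z_i$. In particular, residuals are nonzero almost surely.

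Inequality (5) with $J=\{i\}$ now shows that, almost surely,
$$
\operatorname{sign}(z_i^\top h_j)=\operatorname{sign}(z_i^\top h_j^{-i}). \tag{6}
$$
This is trivially true for a fixed vector as well.

We use Sheppard's formula: for a spherically symmetric $z$ with no atom at zero, $z^\top u$ and $z^\top v$ have different signs with probability $\angle(u,v)/\pi$. Let $D$ be the event that $z_i^\top h_1$ and $z_i^\top h_2$ have different signs. Using (6) and conditioning on all rows but $i$,
$$
\pi\,\mathbb Q(D\mid\mathcal F)=\mathbb E\big[\angle(h_1^{-i},h_2^{-i})\mid\mathcal F\big].
$$
Next, replace $Z_K$ by $\Omega Z_K$, where $\Omega$ is an independent Haar orthogonal matrix. This preserves the conditional law given $\mathcal F$ and leaves both fits unchanged. The row of $\Omega$ indexed by $i$ is uniform on the sphere, so
$$
\pi\,\mathbb Q(D\mid\mathcal F)=\mathbb E\big[\angle(Z_Kh_1,Z_Kh_2)\mid\mathcal F\big].\qquad∎
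$$

### A.3 Proof of Theorem 2

Let $I=[n-m]$ and $J=[n]\setminus I$. First take $\phi$ continuous with compact support in $\{\|r\|>0\}$. Let $B_\eta$ be the ball of radius $\eta$ in $\mathbb R^m$, and define
$$
A_\eta=\frac1{\operatorname{vol}(B_\eta)}\,\mathbb E\big[\phi(h,\|r\|,Z^\top Z)\,\det(V_{JJ})\,\mathbb 1\{r_J\in B_\eta\}\big].
$$
We compute the limit of $A_\eta$ as $\eta\to0$ in two ways.

**In-sample computation.** Rotate $Z$ by an independent Haar matrix. This leaves $\phi$ unchanged and replaces $(r_J,V_{JJ})$ by $(H^\top r,H^\top VH)$, where $H$ is a uniform $n\times m$ orthonormal frame. Given $Z$, the density of $H^\top r$ is maximal and continuous at zero, where it equals
$$
\frac{\Gamma(n/2)}{\pi^{m/2}\,\Gamma((n-m)/2)}\,\|r\|^{-m}.
$$
As $s\to0$, the law of $H$ given $H^\top r=s$ converges to that of a uniform frame in $r^\perp$. For such a frame, the Cauchy–Binet formula gives
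$$
\mathbb E\det(H^\top VH)=e_m(V_\perp)\Big/\binom{n-1}{m}.
$$
Since $\|r\|$ is bounded below on the support of $\phi$, dominated convergence yields
$$
A_\eta\to\mathbb E\big[(2\pi\|h\|^2)^{-m/2}\,L_m\,\phi(h,\|r\|,Z^\top Z)\big]. \tag{7}
$$

**Out-of-sample computation.** Fix $X$ and $y_I$. The map $\Psi:y_J\mapsto r_J$ is the Lipschitz gradient of a convex function. For almost every $(X,y_I)$, its Jacobian is $V_{JJ}$ almost everywhere. Its fibers are convex, and almost all of them are countable by the area formula. Hence almost every fiber has at most one point.

Let $\ell$ be the objective (1) on the rows $I$, and let $\beta^\circ$ be its unique minimizer. By the optimality conditions, $\Psi(y_J)=s$ holds if and only if $y_J=X_Jb+s$ for some minimizer $b$ of $\ell(b)-s^\top X_Jb$. In that case $\hat\beta=b$.

Because $\ell$ is closed and convex with a unique minimizer, its conjugate is differentiable at zero (Rockafellar, 1970, Theorem 27.1). Thus the tilted problem has minimizers for all small $s$, and they converge to $\beta^\circ$ as $s\to0$.

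Let $f(y_J)$ be the product of $\phi$ and the conditional density of $y_J$ given $X_J$. The area formula gives
$$
\frac1{\operatorname{vol}(B_\eta)}\int f\,\det(V_{JJ})\,\mathbb 1\{\Psi\in B_\eta\}\,dy_J
=\frac1{\operatorname{vol}(B_\eta)}\int_{B_\eta}\sum_{y_J\in\Psi^{-1}(s)}f(y_J)\,ds .
$$
The right side tends to $f(X_J\beta^\circ)$. It is bounded by $\|\phi\|_\infty(2\pi\sigma^2)^{-m/2}$, so we may integrate the limit over $(X,y_I)$.

At $y_J=X_J\beta^\circ$, we have $Z_Jh^\circ=0$, $h=h^\circ$ and $\|r\|=\|r^\circ\|$. Given $Z_I$, the density of $Z_Jh^\circ$ at zero is $(2\pi\|h^\circ\|^2)^{-m/2}$. Conditioning on $Z_Jh^\circ=0$ gives the law of $Z^*$. Therefore
$$
A_\eta\to\mathbb E\big[(2\pi\|h^\circ\|^2)^{-m/2}\,\phi(h^\circ,\|r^\circ\|,Z^{*\top}Z^*)\big]. \tag{8}
$$

Equate (7) and (8), and replace $\phi$ by $(2\pi\|h\|^2)^{m/2}\phi$. The two sides of the theorem then define measures on $\{\|r\|>0\}$ with the same finite integrals for compactly supported continuous functions. These measures coincide. ∎

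### A.4 Expansion of the likelihood ratio

**Lemma 8.** *Fix $c,t_0>0$, and let $1\le m\le t_0\sqrt n$. For large $n$,*
$$
L_m\le C(t_0)\,(R/\mathrm{GCV})^{m/2}.
$$
*Moreover, uniformly on $\{N\ge cn,\ r\ne0\}$,*
$$
L_m=(1+o(1))\Big(\frac{R}{\mathrm{GCV}}\Big)^{m/2}\exp\Big(\frac{m^2}{4n}-\frac{m^2N_2}{2N^2}\Big). \tag{9}
$$

*Proof.* Stirling's formula gives
$$
\frac{2^{m/2}\,\Gamma(n/2)}{\Gamma((n-m)/2)}=n^{m/2}e^{-m^2/(4n)+o(1)},\qquad 
m!\binom{n-1}{m}=n^me^{-m^2/(2n)+o(1)}.
$$
Recall that $\mathrm{GCV}=n\|r\|^2/N^2$. The first claim follows from $m!\,e_m(V_\perp)\le N^m$.

Let $\mu_j\in[0,1]$ be the eigenvalues of $V_\perp$. Then $M=\sum_j\mu_j=N+O(1)$ and $\sum_j\mu_j^2=N_2+O(1)$. The ratio $m!\,e_m(V_\perp)/M^m$ is the probability that $m$ independent draws from the distribution $(\mu_j/M)_j$ are distinct.

Apply the Chen–Stein bound (Arratia et al., 1989, Theorem 1) to the number of coinciding pairs. Each pair is independent of all pairs disjoint from it, and $\max_j\mu_j/M\le1/M$. The probability of no coincidence is therefore
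$$
\exp\Big(-\binom m2\sum_j\mu_j^2/M^2\Big)+O(m^3/M^2).
$$
On $\{N\ge cn\}$, the exponent is bounded and the error is $O(n^{-1/2})$. Also $(M/N)^m\to1$. This proves (9). ∎

## B Proofs in Section 5

### B.1 Reduction to Gaussian responses

Under Assumption 1, define
$$
\beta_0=\Theta\,\mathbb E[\Theta^\top x\,y],\qquad \varepsilon=y-X\beta_0,\qquad \sigma^2=\mathbb E\varepsilon_1^2>0.
$$
Extend $\Theta$ to $\bar\Theta$, and define $Z$ and $h$ by (4). The rows of $Z$ have identity second-moment matrix, so $r=Zh$ and $R=\|h\|^2$ still hold.

Let $q=d+1$. Let $W$ consist of the first $q$ columns of $Z$, and write $w$ for a generic row of $W$. The law of $w$ is fixed, has a density and has finite fourth moments. The remaining columns of $Z$ are standard Gaussian and independent of $W$. The law $\mathbb Q$ is obtained by making $w$ standard Gaussian too.

Call a statistic *invariant* if it is a function of $Z^\top Z$ and $\zeta$. Examples are $h$, $\|r\|$, $W^\top r$, $N$, $N_2$ and
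$$
\Delta_n=(W^\top W-nI_q)/\sqrt n.
$$
Let $\Delta_{\mathbb P}$ and $\Delta_{\mathbb Q}$ be centered Gaussian symmetric matrices with the covariance of $ww^\top$ under $\mathbb P$ and $\mathbb Q$, respectively. The density of $\Delta_{\mathbb Q}$ is proportional to $\exp(-\operatorname{tr}\Delta^2/4)$.

**Lemma 9 (Change of measure).** *A sequence of invariant events has vanishing probability under $\mathbb P$ if and only if it does under $\mathbb Q$. Suppose $S_n$ is invariant and $(S_n,\Delta_n)$ converges in law under $\mathbb Q$. Then it also converges under $\mathbb P$. The two limits have the same conditional law given the second coordinate, whose law under $\mathbb P$ is that of $\Delta_{\mathbb P}$.*

*Proof.* By rotational invariance of the Gaussian columns, the law of $Z^\top Z$ given $W$ depends only on $W^\top W$. It is the same under $\mathbb P$ and $\mathbb Q$.

Since $w$ has a density, $ww^\top$ has a nonsingular covariance on the space of symmetric matrices, and a sum of $q$ independent copies has a density on that space. We use Prohorov's theorem in its multivariate form (see Bally and Caramellino, 2016). It states that, for i.i.d. vectors with finite nonsingular covariance, the central limit theorem holds in total variation whenever some partial sum has an absolutely continuous component. Thus $\Delta_n$ converges in total variation under each law.

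Let $\rho$ be the density of $\Delta_{\mathbb P}$ divided by that of $\Delta_{\mathbb Q}$. It is continuous and positive. For uniformly bounded invariant $F_n$ and any continuous, compactly supported $f$, we obtain
$$
\mathbb E_{\mathbb P}[F_nf(\Delta_n)]-\mathbb E_{\mathbb Q}[F_nf(\Delta_n)\rho(\Delta_n)]\to0 .
$$
Letting $f$ increase to one proves both claims. ∎

By Assumption 2 and Section A.2, $r\ne0$ almost surely. Take $m=\lceil\sqrt n\rceil$ in (9), and use $\mathbb E_{\mathbb Q}L_m\le1$ with Markov's inequality. For every $c>0$, under either law,
$$
\Pr\big(N\ge cn,\ R>2\,\mathrm{GCV}\big)\to0. \tag{10}
$$
Since $R\ge\sigma^2$, Assumption 3 and (10) imply that, under either law,
$$
R=O_p(1),\qquad \|r\|^2/n=O_p(1),\qquad n/\|r\|^2=O_p(1). \tag{11}
$$
Sections B.2 and B.3 work under $\mathbb Q$ and use only Assumption 2 and (11).

### B.2 Stability and concentration of the fit

**Lemma 10 (Deleting rows).** *If $1\le m=O(\sqrt n)$, then $\|h-h^\circ\|\to0$ and $\|r^\circ\|/\|r\|\to1$ in probability.*

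*Proof.* Let $B_n=\log n$, and add the constraint $\|h(b)\|\le B_n$ to the penalty. By (11), the constrained problem is feasible for large $n$.

It is also well posed. A minimizer exists by compactness. If there were two, their midpoint would lie in the interior of the constraint set and would solve the unconstrained problem. Both points would then solve the unconstrained problem, contradicting Assumption 2.

Add an independent row with index $0$. Consider the constrained fits on the four sets
$$
[n],\qquad[n-m],\qquad[n]\cup\{0\},\qquad[n-m]\cup\{0\}.
$$
Write $\bar h$ and $\bar h^\circ$ for the first two. The vector $\bar h^\circ$ has norm at most $B_n$ and is independent of the rows outside $[n-m]$. By Lemma 7(b), the four padded residual vectors are therefore within $O_p(B_n\sqrt m)$ of one another.

With probability tending to one, $\bar h=h$ and $\|r\|\ge\sqrt n/B_n$. So the angle between the last two residual vectors, restricted to their overlap $K=[n-m]\cup\{0\}$, tends to zero in probability. Theorem 1 with $i=0$ gives
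$$
\mathbb E\,\angle(\bar h,\bar h^\circ)\to0.
$$

Both vectors have first coordinate $\sigma$, and $\|\bar h\|=O_p(1)$. It follows that $\|\bar h-\bar h^\circ\|\to0$ in probability. The constraint is thus inactive at $\bar h^\circ$ with probability tending to one, and then $\bar h^\circ=h^\circ$. Both claims follow. ∎

Let $\hat a\in\mathbb R^q$ consist of the first $q$ coordinates of $h/\|h\|$.

**Lemma 11 (Concentration).** *Every subsequence has a further subsequence along which, in probability,*
$$
\frac{W^\top r}{\sqrt n\,\|r\|}\to a,\qquad\hat a\to a,\qquad\frac{\|r\|}{\sqrt{nR}}\to\nu,
$$
*for a deterministic vector $a\in\mathbb R^q$ and a constant $\nu>0$.*

*Proof.* **In-sample quantities.** Let
$$
\mathcal G=\big\{\|h\|\le B_n,\ \|r\|\le B_n\sqrt n,\ \|W\|_F\le B_n\sqrt n\big\}.
$$
This event has probability tending to one. If $Z,Z'\in\mathcal G$ and $\|Z-Z'\|_F=O(1)$, Lemma 7(a) gives $\|r-r'\|=O(B_nn^{1/4})$. Hence $\|r\|/\sqrt n$ and $W^\top r/n$ differ by $o(1)$ between $Z$ and $Z'$.

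By Gaussian concentration, any two sets whose probabilities are bounded below are at distance $O(1)$. Apply this to a sublevel set and a superlevel set of one of these statistics, each intersected with $\mathcal G$. It shows that the statistic differs from its median by $o_p(1)$. By (11), we can pass to a subsequence along which $\|r\|/\sqrt n$ has a positive finite limit and $W^\top r/(\sqrt n\|r\|)\to a$.

**Out-of-sample quantities.** Fix $j\le q$, and let $u_j$ be the $j$th coordinate vector in $\mathbb R^{p+1}$. We have shown that $\angle(r,Zu_j)\to\arccos a_j$.

Let $K$ be the set of the last $m=\lceil\sqrt n\rceil$ rows. By rotational invariance, restriction to $K$ acts as a uniformly random projection of rank $m\to\infty$. Thus $\angle(Z_Kh,Z_Ku_j)\to\arccos a_j$ in probability as well.

Apply Theorem 1 with $h_1=h$, $h_2=u_j$ and $i=n$. Its left side tends to $\arccos a_j$ in probability. By Lemma 10, used with $1$ and with $m$ deleted rows, its right side equals $\angle(h^\circ,u_j)+o_p(1)$. Using Lemma 10 once more gives $\hat a_j\to a_j$.

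Finally, $\hat a_1=\sigma/\sqrt R$ and $R=O_p(1)$. Hence $a_1>0$ and $R\to\sigma^2/a_1^2$, which gives the last limit. ∎

### B.3 The limit law under Gaussian responses

**Lemma 12.** *Along a subsequence as in Lemma 11, $N/n\to\nu$ in probability, and*
$$
\Big(\sqrt n\log\frac{\hat R}{R},\ \Delta_n\Big)\ \xrightarrow{d}\ 
\Big(a^\top\Delta_{\mathbb Q}a+\sqrt{4/\nu-2-2\|a\|^4}\;\gamma,\ \Delta_{\mathbb Q}\Big),
$$
*where $\gamma\sim\mathcal N(0,1)$ is independent of $\Delta_{\mathbb Q}$.*

*Proof.* Let $\mathcal A=\{N\ge\nu n/4\}$. On $\mathcal A$, set
$$
S_n=\sqrt n\log(\hat R/R),\qquad v_n=4n/N-2.
$$
Off $\mathcal A$, set $S_n=+\infty$ and $v_n=2$. Then $v_n$ is bounded.

Fix $t>0$, and let $m=\lceil t\sqrt n\rceil$ and $t_n=m/\sqrt n$. Integrating over $\zeta$ gives
$$
\mathbb E_\zeta(R/\hat R)^{m/2}=(R/\mathrm{GCV})^{m/2}\exp\Big(\frac{m^2(N-N_2)}{2N^2}\Big).
$$
Hence (9) becomes
$$
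L_m\mathbb 1_{\mathcal A}=(1+o(1))\,\mathbb E_\zeta\exp\big(-t_nS_n/2-t_n^2v_n/8\big), \tag{12}
$$
with a uniform error term. Since $\mathbb EL_m\le1$ for every choice of $t$, the expectations $\mathbb Ee^{-tS_n/2}$ are bounded for every $t>0$. The exponentials in (12) are therefore uniformly integrable.

Let $\psi\ge0$ be bounded and continuous, and let $\chi=\mathbb 1\{\|r\|\ge\nu\sqrt{nR}/2\}$. We apply Theorem 2 with $\phi=\chi\,\psi(\Delta_n)$.

**The left side.** On $\mathcal A^c\cap\{\chi=1\}$, we have $R/\mathrm{GCV}\le1/4$. Lemma 8 then gives $L_m\le C2^{-m}$, so this event contributes $o(1)$. On $\mathcal A$, we may drop $\chi$, because $\chi\to1$ in probability and the integrand is uniformly integrable.

**The right side.** By Lemmas 10 and 11, the indicator $\chi$ evaluated at $(h^\circ,\|r^\circ\|)$ tends to one. Let $\hat a^\circ$ be defined from $h^\circ$ as $\hat a$ is from $h$; it tends to $a$.

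Given the first $n-m$ rows, the last $m$ rows of $Z^*$ are independent. Their first $q$ coordinates have law $\mathcal N(0,I_q-\hat a^\circ\hat a^{\circ\top})$, and so have Gram matrix $m(I_q-aa^\top)+o_p(m)$. Thus $\Delta_n$, evaluated at $Z^*$, converges in law to $\Delta_{\mathbb Q}-taa^\top$.

**Passing to the limit.** Let $(S,v,\Delta)$ be any subsequential limit in law of $(S_n,v_n,\Delta_n)$, allowing $S=+\infty$. The exponential moment bound excludes $S=-\infty$. The matrix $\Delta$ has the law of $\Delta_{\mathbb Q}$, and we have shown that
$$
\mathbb E\big[e^{-tS/2-t^2v/8}\,\psi(\Delta)\big]=\mathbb E\,\psi(\Delta-taa^\top)\qquad\text{for all }t>0. \tag{13}
$$

Take $\psi=1$ and let $t\downarrow0$. Dominated convergence gives $S<\infty$ almost surely. Hence $\mathbb Q(\mathcal A)\to1$ and $\mathrm{GCV}/R\to1$. By Lemma 11, this means that $N/n\to\nu$, so $v=4/\nu-2$ is constant.

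The density of $\Delta_{\mathbb Q}$ gives the shift formula
$$
\mathbb E\,\psi(\Delta-taa^\top)=\mathbb E\big[\psi(\Delta)\exp\big(-t\,a^\top\Delta a/2-t^2\|a\|^4/4\big)\big].
$$
Comparing with (13), we find that almost surely, for all rational $t>0$,
$$
\mathbb E\big[e^{-tS/2}\mid\Delta\big]=\exp\Big(-\frac t2\,a^\top\Delta a+\frac{t^2}{8}\big(v-2\|a\|^4\big)\Big).
$$
A Laplace transform on an interval determines the law. Thus $S$ given $\Delta$ is $\mathcal N(a^\top\Delta a,\ v-2\|a\|^4)$, which identifies every subsequential limit. ∎

### B.4 Proof of Theorem 4

It suffices to argue along a subsequence as in Lemma 11. By Lemmas 9 and 12, under $\mathbb P$ we have $N/n\to\nu$, and $\sqrt n\log(\hat R/R)$ converges to a centered normal law with variance
$$
\operatorname{Var}\big[(a^\top w)^2\big]+\frac4\nu-2-2\|a\|^4=\kappa-1+\frac{4(1-\nu)}{\nu}. \tag{14}
$$
Here, with $\gamma\sim\mathcal N(0,1)$ independent of $w$,
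$$
\kappa=\mathbb E\Big[\big(a^\top w+\sqrt{1-\|a\|^2}\,\gamma\big)^4\Big]=\mathbb E(a^\top w)^4+3-3\|a\|^4 .
$$
The variable raised to the fourth power has a density and unit second moment, so $\kappa>1$. Since $\mathrm{df}/(n-\mathrm{df})\to(1-\nu)/\nu$, it remains to prove that $\hat\kappa\to\kappa$.

Let $\bar r=\sqrt n\,r/\|r\|$. Given $W$, the law of $Z$ is invariant under rotations that fix the columns of $W$. We can therefore write
$$
\bar r=Wa_n+\tau_n\sqrt n\,u, \tag{15}
$$
where, given $(W,a_n,\tau_n)$, the vector $u$ is uniform on the unit sphere of $\operatorname{col}(W)^\perp$. Lemmas 9 and 11 give $a_n\to a$ and $\tau_n^2\to1-\|a\|^2$.

Realize $u$ by normalizing the projection of an independent vector $G\sim\mathcal N(0,I_n)$ onto $\operatorname{col}(W)^\perp$. The discarded component of $G$ has norm $O_p(1)$. Since $w$ has finite fourth moments,
$$
\big\|\bar r-Wa-\sqrt{1-\|a\|^2}\,G\big\|_4=o_p(n^{1/4}).
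$$
The law of large numbers now gives $\hat\kappa=\|\bar r\|_4^4/n\to\kappa$. Thus $\hat s^2$ converges to (14), and Slutsky's lemma completes the proof. ∎

### B.5 Proof of Corollary 5

Part 1 holds because $N_2=N$ for polyhedral penalties. For the other parts, write
$$
\sqrt n\log(\hat R/R)=\sqrt n\log(\mathrm{GCV}/R)+b_n\zeta,\qquad b_n^2=4n(N-N_2)/N^2 .
$$

In part 2, we may pass to a subsequence along which $b_n$ converges in probability to a constant $b$. The characteristic function of the left side then equals that of $\sqrt n\log(\mathrm{GCV}/R)$ multiplied by $e^{-b^2t^2/2}$, up to $o(1)$. So $\sqrt n\log(\mathrm{GCV}/R)$ is asymptotically normal with variance (14) minus $b^2$. This is the limit of $\hat\kappa-1+4(nN_2/N^2-1)$, and it is positive because $nN_2\ge N^2$.

For part 3, condition on the data. If the interval built from GCV misses $R$, then by symmetry of $\zeta$, the interval (3) misses $R$ with conditional probability at least $1/2$. The claim follows from Theorem 4. ∎

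### B.6 Proof of Theorem 6

We work under $\mathbb P$, along a subsequence as in Section B.4. Let $\Pi$ be the orthogonal projection onto the span of $r$ and the columns of $W$. Its rank is at most $q+1$. Finite fourth moments give $\max_i\|w_i\|^2=o_p(\sqrt n)$, so (15) implies
$$
\max_i\Pi_{ii}=o_p(n^{-1/2}).
$$

The law of the data is unchanged by a Haar rotation $\Omega$ of $\ker\Pi$. This rotation fixes $(W,r,N)$ and replaces $V$ by $\Omega V\Omega^\top$. Let $\delta_i=(\Omega V\Omega^\top)_{ii}-N/n$. Averaging over $\Omega$,
$$
\mathbb E_\Omega[\Omega V\Omega^\top]=\Pi V\Pi+\frac{\operatorname{tr}[(I-\Pi)V]}{n-\operatorname{rank}\Pi}\,(I-\Pi).
$$
Therefore $\max_i|\mathbb E_\Omega\delta_i|=o_p(n^{-1/2})$.

For any matrix $D$, the map $\Omega\mapsto\operatorname{tr}(D\Omega V\Omega^\top)$ is $2\|D\|_F$-Lipschitz in Frobenius norm. By concentration on the special orthogonal group (Meckes, 2019, Chapter 5), it is sub-Gaussian about its mean, with variance proxy $C\|D\|_F^2/n$.

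Taking $D$ to be each coordinate projection gives $\max_i|\delta_i|=O_p(\sqrt{\log n/n})$. Taking $D=\operatorname{diag}(\bar r_i^2)$, for which $\|D\|_F^2=n\hat\kappa$, gives $n^{-1}\sum_i\bar r_i^2\delta_i=o_p(n^{-1/2})$. A Taylor expansion now yields
$$
\frac{\mathrm{ALO}}{\mathrm{GCV}}\overset{d}{=}\frac1n\sum_i\bar r_i^2\Big(1+\frac{n\delta_i}{N}\Big)^{-2}
=1-\frac2N\sum_i\bar r_i^2\delta_i+O_p\Big(\frac{\log n}{n}\Big)=1+o_p(n^{-1/2}).
$$

The bound on $\max_i|\delta_i|$ also shows that the half-width of (2) is $z_\alpha\,\mathrm{ALO}\,\sqrt{(\hat\kappa-1+o_p(1))/n}$. For a polyhedral penalty, Corollary 5 shows that $\sqrt n(\mathrm{ALO}/R-1)$ is asymptotically normal with variance $\kappa-1+4\delta/(1-\delta)$. The coverage formula follows. ∎

### B.7 Proof of Proposition 3

In all three cases, comparing the objective with its value at $b=0$ gives $\|r\|\le\|y\|=O_p(\sqrt n)$.

**Case 1.** The range of $I-V$ lies in the column space of $X$, so $\mathrm{df}\le p$.

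**Case 2.** If $g(b)-n\mu\,b^\top\Sigma b/2$ is convex, then
$$
N\ge n\Big(1+\frac{\|X\Sigma^{-1/2}\|_{\mathrm{op}}^2}{n\mu}\Big)^{-1}
$$
(Bellec and Shen, 2022; see also Lemma 1 of Bellec et al., 2023). Since $p\le Cn$, the operator norm is $O_p(\sqrt n)$.

**Case 3.** It suffices to verify (11). Indeed, Lemmas 9 and 12 then show that every subsequence has a further subsequence along which $N/n$ tends to a positive constant.

The comparison with $b=0$ also gives $\|\hat\beta\|_1\le\|y\|^2/(2\lambda)=O_p(\sqrt n)$. Standard Gaussian singular value bounds give $\|X\|_{\mathrm{op}}=O_p(\sqrt n)$. With a union bound, they also give a constant $\eta>0$ such that, with probability tending to one, every set of at most $\eta n$ columns of $X$ has smallest singular value at least $\eta\sqrt n$.

Let $T$ index the $\min(p,\lfloor\eta n\rfloor)$ largest entries of $\hat\beta$ in absolute value. Then
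$$
\|\hat\beta_{T^c}\|\le\frac{\|\hat\beta\|_1}{\sqrt{\lfloor\eta n\rfloor}},\qquad 
\eta\sqrt n\,\|\hat\beta_T\|\le\|X\hat\beta\|+\|X\|_{\mathrm{op}}\|\hat\beta_{T^c}\|.
$$
Since $\|X\hat\beta\|\le2\|y\|$, we obtain $\|\hat\beta\|=O_p(1)$, and hence $R=O_p(1)$.

It remains to bound $\|r\|$ from below. On $\{\mathrm{df}\ge n/2\}$, the optimality conditions give
$$
\|X\|_{\mathrm{op}}\|r\|\ge\|X^\top r\|\ge\lambda\sqrt{n/2}.
$$
On $\{\mathrm{df}<n/2\}$, (10) and $R\ge\sigma^2$ give $\|r\|^2\ge n\sigma^2/8$, except on an event of vanishing probability. In both cases $n/\|r\|^2=O_p(1)$, which proves (11). ∎
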